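\documentclass[reqno]{article}
\usepackage{amsmath,amsfonts,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}

\renewcommand\le{\leqslant}
\renewcommand\ge{\geqslant}
\newcommand\eps{\varepsilon}
\newcommand\la{\lambda}
\renewcommand\Pr{{\mathbb P}}
\newcommand\E{{\mathbb E}}
\newcommand\FF{{\mathbb F}}
\newcommand\cF{\mathcal{F}}
\newcommand\cN{\mathcal{N}}
\newcommand\cT{\mathcal{T}}
\newcommand\cl{\operatorname{cl}}
\newcommand\Po{\mathrm{Po}}
\newcommand\dto{\overset{\mathrm{d}}{\to}}
\newcommand\op{o_{\mathrm{p}}}
\newcommand\Op{O_{\mathrm{p}}}

\begin{document}
\title{The critical window of the homological phase transition in a random hypergraph}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Bollob\'as and Riordan used a martingale to describe the giant component of the random $k$-uniform hypergraph inside and above its critical window. We treat the higher-dimensional form of this problem, in which cycles are the top homology classes of the Linial--Meshulam complex and the giant component is replaced by the giant shadow. Over the reals, Linial and Peled located this transition to within $o(n^{k-1})$ edges. We show that, for every $k\ge3$ and every field, the first non-trivial cycle and the giant shadow appear within a bounded number of edges of each other, at a time that is asymptotically normal with an explicit variance of order $n^{k-1}$. We also find the limit law of the top Betti number inside the window and throughout the sparse supercritical regime.
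\end{abstract}

\section{Introduction and results}

Fix $k\ge3$, and write $H_k(n,p)$ for the hypergraph on $[n]$ that contains each $k$-set as an edge with probability $p$, independently. This paper is about the phase transition at which $H_k(n,p)$ acquires its first large cycle. We determine the width of the critical window and the limit laws inside and above it.

Components and cycles can be carried over from graphs to hypergraphs in more than one way. One is to join edges that share $r$ vertices. For $r=1$, Bollob\'as and Riordan~\cite{BR} proved that the giant component has asymptotically normal size throughout the supercritical regime, and that the limit law of Aldous~\cite{Aldous} holds inside the window. They drew attention to larger $r$, for which the threshold and the size of the giant were later found in~\cite{CKP,CKK}; see also~\cite{DK}. These transitions are continuous, as for graphs.

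The other way, which we follow, is through linear algebra. Put $d=k-1$ and $N=\binom nd$, call a $d$-set a \emph{ridge}, and identify a hypergraph with its set of edges. Fix a field $\FF$. The \emph{boundary} of a $k$-set $f$ is $\partial f=\sum_\sigma[f:\sigma]\sigma$, summed over the $k$ ridges $\sigma\subset f$, where $[f:\sigma]=(-1)^i$ if $\sigma$ omits the $i$th smallest vertex of $f$. A \emph{cycle} of $H$ is a vector $z\in\FF^H$ with $\partial z=0$. Over $\FF_2$ this is a set of edges covering each ridge an even number of times. The \emph{nullity} $\beta(H)$ is the dimension of the space of cycles. For $H=H_k(n,p)$ it is the top Betti number of the $d$-dimensional Linial--Meshulam complex~\cite{LM,MW}.

The \emph{closure} $\cl(H)$ consists of the $k$-sets whose boundaries lie in the span of the boundaries of the edges of $H$. We set
\[
 \rho(H)=|\cl(H)|\Big/\binom nk .
\]
The set $\cl(H)\setminus H$ is the \emph{shadow} of $H$~\cite{LNPR}. For a graph, the closure is the set of pairs lying in a common component, so a shadow of positive density is the same thing as a giant component. Finally, a \emph{clique} is a complete $k$-uniform hypergraph on $k+1$ vertices. Each clique supports a cycle, and a cycle of $H$ is \emph{trivial} if it is spanned by those of the cliques in $H$. When $np$ is bounded, so is the expected number of cliques.

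The transition occurs at $p\sim c_*/n$, for a constant $c_*$ defined below. Aronshtam and Linial~\cite{AL} showed that non-trivial cycles exist above this point. Linial and Peled~\cite{LP} proved that over $\mathbb R$ there are none below it, and that the density of the shadow jumps there from $0$ to a positive constant. Their spectral method is confined to characteristic zero, and it determines the nullity, and the number of edges at the transition, up to an error $o(N)$. The experiments in~\cite{KLNP} indicate that the transition is far more abrupt than this. We know of no earlier determination of the window, or of a limit law within it, for any $k\ge3$ or any field. For the simpler question of when an ordinary sparse random hypergraph acquires a $2$-core, a Gaussian window was found by Dembo and Montanari~\cite{DM}.

For $\la>0$ put
\[
 a=1-e^{-\la},\qquad b=a-\la e^{-\la},\qquad c=\la/a^d,\qquad \psi=\la a/k-b .
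\]
As functions of $\la$, both $c$ and $\psi$ have derivatives with the sign of $e^\la-1-d\la$, which changes sign once, at some $\la_0>1$. Also $\psi(0+)=0$ and $\psi\to\infty$. Hence $\psi$ has a unique positive zero $\la_*$, and $\la_*>\la_0$. A star will denote a value at $\la_*$, and we set $\rho_*=a_*^k$; thus $b_*=c_*\rho_*/k$. From now on we regard $\la,a,b,\psi$ as functions of $c$, using the branch $\la>\la_0$. Then $a(c)$ is the largest solution of $a=1-e^{-ca^d}$, and $d\psi/dc=a^k/k$. Define
\begin{equation}\label{UV}
 V(c)=\la a/k-(1-a)(\la-a),\qquad U(c)=V(c)-ca^{2k}/k .
\end{equation}
We shall see that $U(c)>0$ for $c\ge c_*$.

We write \emph{whp} for `with probability tending to $1$', and $\op$, $\Op$ for the usual orders of magnitude in probability. Let $(H_m)$ be the process that adds the $k$-sets one at a time in uniformly random order. Let $\tau$ be the first $m$ for which $H_m$ has a non-trivial cycle, and $T_x$ the first $m$ for which $\rho(H_m)\ge x$.

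\begin{theorem}\label{th1}
Fix $k\ge3$ and a field $\FF$. There is a sequence $m_n=(c_*/k+o(1))N$ such that
\[
 \frac{\tau-m_n}{\sqrt N}\dto\cN\bigl(0,U(c_*)/\rho_*^2\bigr).
\]
Moreover, $T_x=\tau+\Op(1)$ for every fixed $0<x<\rho_*$.
\end{theorem}

For $k=3$ we have $c_*\approx2.754$ and $\rho_*\approx0.689$, and the limiting variance is about $0.103$. So the time of the transition fluctuates by order $n$ edges, but once it starts the shadow goes from almost nothing to about $69\%$ of all triples in a bounded number of steps.

Our second result is the counterpart of the two theorems of~\cite{BR}. It shows that the window has relative width $n^{-(k-1)/2}$. We write $X_+=\max\{X,0\}$.

\begin{theorem}\label{th2}
Fix $k\ge3$ and a field $\FF$. Let $H=H_k(n,p)$, where $p\binom nk=m_n+\alpha_n\sqrt N$.

(i) If $\alpha_n\to\alpha\in\mathbb R$, then, with $X\sim\cN(\rho_*\alpha,V(c_*))$,
\[
 \bigl(\beta(H)/\sqrt N,\ \rho(H)\bigr)\dto\bigl(X_+,\ \rho_*1_{\{X>0\}}\bigr),
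\]
and the probability that $H$ has a non-trivial cycle tends to $\Pr(X>0)$.

(ii) If $\alpha_n\to\infty$ and $np\to c\in[c_*,\infty)$, then $\rho(H)=a(c)^k+\op(1)$, $\beta(H)=\psi(c)N+\op(N)$, and
\[
 \frac{\beta(H)-\E\beta(H)}{\sqrt N}\dto\cN(0,V(c)).
\]
\end{theorem}

In particular, the threshold and the formulae of Linial and Peled hold over every field. We identify the centring $m_n$ only to first order, and its lower-order terms may depend on $\FF$. We do not determine the fluctuations of $\rho(H)$ above the window.

The proof ends, like that in~\cite{BR}, with a martingale whose conditional variances are concentrated. The difficulty is that no exploration process detects cycles, and a bounded number of cycles is invisible in the local limit. The main step, Lemma~\ref{fill}, shows that a large constant number of independent large cycles must cover almost all the edges that local considerations allow. For ordinary sparse random matrices over $\FF_2$, facts of this kind come from exact first moment calculations~\cite{DuM,PS}. We use instead two much cruder counts, which tolerate the geometry of the ridges.

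Several ideas are borrowed. Pinning coordinates to remove short linear relations is used in~\cite{rank}. The count in Lemma~\ref{rk} is in the spirit of the entropy inequalities of~\cite{BS}. The recursion \eqref{rec} is a form of the matching recursion in~\cite{BLS,Lelarge}, and is close to the one in~\cite{LP}. Lemma~\ref{exp} adapts an argument of Luczak and McDiarmid~\cite{LMcD}. A variance is computed from two correlated copies, as here, in~\cite{2sat}.

\section{Proofs}

We begin with some standard facts. The \emph{incidence graph} of a hypergraph joins each edge to its $k$ ridges. Let $\cT_c$ be the random tree whose root is a ridge, in which each ridge has $\Po(c)$ child edges and each edge has $d$ child ridges. Let $Y=H_k(n,p)$ with $np\to c$. When we explore the incidence graph of $Y$ for a bounded number of steps, each edge found brings in a random vertex, which whp is new. So the balls of fixed radius about any fixed number of distinct ridges converge jointly to those of independent copies of $\cT_c$. By the second moment method, the average of a bounded function of a ball over all ridges, all edges or all $k$-sets converges in probability. In the last two cases the $k$ branches are asymptotically independent copies of $\cT_c$. We refer to all this as \emph{local convergence}. Also, whp $|Y|\sim cN/k$, $\sum_\sigma\deg(\sigma)^k=O(N)$, and every ridge has degree at most $\log n$.

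Given an edge $f$ and a ridge $\sigma\subset f$, call the pair $(\sigma,f)$ \emph{$0$-frozen} always. Call it \emph{$(R+1)$-frozen} if $\sigma$ lies in an edge $g\ne f$ such that $(\sigma',g)$ is $R$-frozen for all other ridges $\sigma'$ of $g$. A $k$-set $f$ is \emph{$R$-deep} in $H$ if all pairs $(\sigma,f)$ are $R$-frozen in $H\cup\{f\}$, and \emph{deep} if this holds for every $R$. No ridge has degree one in the support of a cycle. Hence every edge in such a support is deep, and so is every member of $\cl(H)\setminus H$.

The same recursion defines when the root of $\cT_c$ is $R$-frozen. This has probability $a_R$, where $a_0=1$ and $a_{R+1}=1-\exp(-ca_R^d)$, so $a_R\downarrow a(c)$. Thus the proportion of $k$-sets that are $R$-deep in $Y$ tends to $a_R^k$, as does the proportion of edges. Let $W_R$ be the set of ridges of $R$-deep edges. Then $|W_R|/N$ tends to a limit, which decreases to $\Pr(\Po(\la)\ge2)=b(c)$ as $R\to\infty$.

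We quote one result about $Y$, due to Aronshtam, Linial, \L uczak and Meshulam~\cite[Theorem 4.1]{ALLM}.

\begin{lemma}\label{small}
For every $c>0$ there is a $\delta>0$ such that whp every non-empty subhypergraph of $H_k(n,c/n)$ with no ridge of degree one either contains a clique or has at least $\delta N$ edges.
\end{lemma}

Throughout, $\delta$ is the constant given by Lemma~\ref{small} for $c=3c_*$. Let $q$ be the characteristic of $\FF$, or $q=2$ if the characteristic is zero. The nullity of any hypergraph over $\FF_q$ is at least its nullity over $\FF$. In Sections~\ref{s1}--\ref{s3} we work over $\FF_q$.

\subsection{Rank and matchings}\label{s1}

A \emph{matching} of a set of edges assigns to each edge one of its ridges, injectively. For a set $D$ of ridges, let $Z(C,D)$ be the space of $z\in\FF_q^C$ such that $\partial z$ vanishes outside $D$.

\begin{lemma}\label{rk}
Let $Y=H_k(n,p)$ with $np\to c$, and let $\eps>0$. Then whp $\dim Z(C,D)\le\eps N$ for every $C\subseteq Y$ and every $D$ such that $C$ has a matching avoiding $D$.
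\end{lemma}

\begin{proof}
Choose a constant $B$ such that whp $\sum_f\prod_{\sigma\subset f}\deg(\sigma)\le Bn^k/4$, where $f$ runs over all $k$-sets. This is possible since the sum is at most $n\sum_\sigma\deg(\sigma)^k$. Let $K$ be a large constant.

Consider pairs $(C,z)$ with $z:C\to\FF_q^K$. The \emph{profile} of such a pair lists, at each ridge $\sigma$, the values $[g:\sigma]z(g)$ for the edges $g\in C$ containing $\sigma$, in lexicographic order of $g$. A \emph{candidate} for a profile is a pair $(f,u)$, with $f$ a $k$-set and $u\in\FF_q^K$, such that $[f:\sigma]u$ is listed at every ridge $\sigma\subset f$. Call $(C,z)$ \emph{admissible} if at least $|C|$ of its non-empty lists sum to zero, and its profile has at most $Bq^{-Kd}n^k$ candidates.

Admissible pairs with $|C|=m$ have at most $2^{N+km}\,2^Nq^{Kdm}$ different profiles: choose the lengths of the lists, then $m$ lists that sum to zero, then the $km-m$ free entries. A pair with a given profile is a set of $m$ of its candidates. So the expected number of admissible pairs with $C\subseteq Y$ is at most
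\[
 \sum_m2^{2N+km}q^{Kdm}\,\frac{(Bq^{-Kd}n^kp)^m}{m!}=4^N\exp(2^kBn^kp).
\]
Hence whp there are at most $e^{B'N}$ of them, where $B'$ does not depend on $K$.

Now fix $Y$ satisfying this and the degree bounds above. Suppose that $C$ has a matching avoiding $D$ and that $\dim Z(C,D)>\eps N$. We first pass to a subspace with few short relations. Run $\lceil n^{1/(4d)}\rceil$ rounds. In each, \emph{pin} every edge of $C$ with probability $n^{-1/(2d)}$, and pass to the subspace of vectors vanishing on the pinned edges. Regard each edge as a linear functional on the current subspace. Call an edge \emph{bad} if it is non-zero and lies in the span of each of $n^{2/3}$ disjoint sets of at most $d$ other edges.

A bad edge becomes zero in the next round with probability at least $1-(1-n^{-1/2})^{n^{2/3}}\ge1/2$. So each edge is bad in at most two rounds on average. It follows that for some outcome and some round we have a subspace $Z'$ of dimension at least $\eps N/2$ with $O(Nn^{-1/(4d)})$ bad edges. Let $C'$ be the set of edges that are non-zero on $Z'$.

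A \emph{configuration} consists of a $k$-set $f$ and, for each ridge $\sigma\subset f$, an edge $g_\sigma\in C'$ containing $\sigma$. There are at most $Bn^k/4$ configurations. We claim that the $k$ functionals $g_\sigma$ are linearly dependent in only $o(n^k)$ of them. In a dependent configuration some $g=g_\sigma$ lies in the span of the other $g_{\sigma'}$, all of which contain the vertex $v$ with $f=\sigma\cup\{v\}$. If $g$ is one of the others, then $f=g$. If not, and $g$ is not bad, take a maximal family of disjoint sets of at most $d$ other edges spanning $g$. The set of the other $g_{\sigma'}$ meets a member of this family, which leaves $O(n^{2/3})$ choices for $v$. So the number of dependent configurations is
\[
 O\bigl(Nn^{2/3}+Nn^{1-1/(4d)}\bigr)(\log n)^d=o(n^k),
\]
as claimed.

Let $z:C'\to\FF_q^K$ consist of $K$ independent uniformly random elements of $Z'$. Each candidate for $(C',z)$ comes from a configuration in which $[f:\sigma][g_\sigma:\sigma]z(g_\sigma)$ does not depend on $\sigma$. For an independent configuration this has probability $q^{-Kd}$. By Markov's inequality, at least half of all choices of $z$ give at most $Bq^{-Kd}n^k$ candidates. The lists at the $|C'|$ ridges matched to edges of $C'$ are non-empty and sum to zero. We have therefore found $\frac12q^{K\eps N/2}$ admissible pairs, which is a contradiction if $K$ is large enough.
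\end{proof}

\subsection{Sets of edges with few ridges}\label{s2}

The aim of this subsection is Lemma~\ref{tight}. We start by constructing a fractional matching. Fix $h>0$. In any hypergraph, for each edge $f$ and ridge $\sigma\subset f$, put $x^{(0)}_{\sigma f}=\infty$ and
\begin{equation}\label{rec}
 x^{(R+1)}_{\sigma f}=h+\sum_{g\supset\sigma,\ g\ne f}y^{(R)}_{g\sigma},\qquad
 y^{(R)}_{g\sigma}=\Bigl(1+\sum_{\sigma'\subset g,\ \sigma'\ne\sigma}1/x^{(R)}_{\sigma'g}\Bigr)^{-1}.
\end{equation}
These quantities decrease with $R$. Fix $R\ge1$, drop the superscript, and set
\[
 s_f=\Bigl(1+\sum_{\sigma\subset f}1/x_{\sigma f}\Bigr)^{-1},\qquad
 w_{f\sigma}=\frac{s_f}{x_{\sigma f}}=\frac{y_{f\sigma}}{y_{f\sigma}+x_{\sigma f}} .
\]
Then $\sum_{\sigma\subset f}w_{f\sigma}=1-s_f$. Since $x^{(R)}\ge x^{(R+1)}$, we also have $\sum_{f\supset\sigma}w_{f\sigma}\le1$.

Say that a $k$-set \emph{crosses} a set $A$ of ridges if some but not all of its ridges lie in $A$. If $A$ is the set of ridges of the edges in $C$, then summing the last inequality over $A$ gives
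\begin{equation}\label{frac}
 |A|\ge|C|-\sum_fs_f+\sum_{f\text{ crosses }A}\ \min_{\sigma\subset f}w_{f\sigma},
\end{equation}
where $f$ runs over edges.

Apply \eqref{rec} to $\cT_{c_*}$, and let $x=x(h)$ be the limit as $R\to\infty$ of the value at the root. Then
\[
 x=h+\sum_gy_g,\qquad y_g=\Bigl(1+\sum_{i=1}^d1/x_{g,i}\Bigr)^{-1},
\]
where $g$ runs over the $\Po(c_*)$ child edges and the $x_{g,i}$ are independent copies of $x$. Let $I$ be the event that the root is $R$-frozen for all $R$, so $\Pr(I)=a_*$.

\begin{lemma}\label{tree}
As $h\to0$ we have $x\to0$ in probability. If $x'$ and $x''$ are independent, each with the law of $x$ conditioned on $I$, then $\log(x'/x'')$ is tight as $h\to0$.
\end{lemma}

\begin{proof}
Take any sequence $h\to0$; we pass to subsequences freely. Call $t=t(h)$ a \emph{gap} if $t\to0$, $t/h\to\infty$, and $|\log(x/t)|\to\infty$ in probability. If $h\le u<u'\le1$ and $u'/u\to\infty$, then there is a gap between $u$ and $u'$. Indeed, split $[\log u,\log u']$ into many long intervals, and let $\log t$ be the midpoint of the one least likely to contain $\log x$.

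Let $t$ be a gap with $\Pr(x>t)\to a'$, and put $\la'=c_*(a')^d$. Each $y_g$ is within a factor $k$ of $\min\{1,x_{g,1},\dots,x_{g,d}\}$. So, with probability tending to $1$, it is much larger than $t$ if all $x_{g,i}>t$, and much smaller than $t$ otherwise. The number of large $y_g$ is asymptotically $\Po(\la')$, whence $a'=1-e^{-\la'}$.

Call $g$ \emph{high} if $x-y_g>t$ and all $x_{g,i}>t$. If at least two of the $y_g$ are large, then the corresponding edges are high and contribute almost all of $x$. Otherwise no edge is high. Let $x_0,\dots,x_d$ be independent copies of $x$, let $s=(1+\sum_i1/x_i)^{-1}$, and let $J$ be the event that all $x_i>t$. By the Palm formula for the Poisson distribution, and symmetry,
\[
 \Pr(\Po(\la')\ge2)+o(1)=\E\sum_{g\text{ high}}\frac{y_g}{x}
 =c_*\,\E\Bigl(\frac{s}{x_0}1_J\Bigr)=\frac{c_*}k\,\E\bigl((1-s)1_J\bigr).
\]
Hence
\[
 \frac{\la'a'}k-\Pr(\Po(\la')\ge2)=\frac{c_*}k\,\E(s1_J)+o(1).
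\]
Either $\la'=0$, or $\la'$ is one of the two positive solutions of $\la/(1-e^{-\la})^d=c_*$. The left-hand side is $\psi$ evaluated at $\la'$, which is negative at the smaller solution and zero at $\la_*$. Thus every gap satisfies
\begin{equation}\label{gap}
 a'\in\{0,a_*\}\qquad\text{and}\qquad\E(s1_J)\to0 .
\end{equation}

If $\Pr(x>\xi)\ge\xi$ for some fixed $\xi>0$, then $\E(s1_J)\ge\xi^k/(1+k/\xi)$ eventually, for any gap. Since gaps exist, this proves the first statement.

If tightness fails, then by taking quantiles we find $\xi>0$ and $u<u'$ with $u'/u\to\infty$ such that $\Pr(x\le u,\,I)\ge\xi$ and $\Pr(x\ge u',\,I)\ge\xi$. Here $u\ge h$, and $u'\to0$ by the first statement, so there is a gap $t$ between them. Off $I$, the ratio $x/h$ is bounded by a finite random variable not depending on $h$. This follows by induction on the first $R$ for which the root is not $R$-frozen, using $y_g\le\min_ix_{g,i}$. So $\Pr(x>t,\,I^c)\to0$, and $\xi\le a'\le a_*-\xi$, contradicting \eqref{gap}.
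\end{proof}

Next we show that the deep edges cannot be split into two large pieces by a small cut.

\begin{lemma}\label{exp}
Let $Y=H_k(n,p)$ with $np\to c_*$, and let $\xi>0$. There is a $\kappa'>0$ such that, for every large enough fixed $R$, whp every set $A$ of ridges with $|W_R\cap A|\ge\xi N$ and $|W_R\setminus A|\ge\xi N$ is crossed by at least $\kappa'N$ $R$-deep edges.
\end{lemma}

\begin{proof}
Choose a small $\eta>0$ with $b(c_*-\eta)>b_*-\xi/4$. Generate $Y$ from $Y^-=H_k(n,(c_*-\eta)/n)$ by adding the other $k$-sets independently, each with probability at least $\eta/(2n)$. Let $W$ be the set of ridges of the $R$-deep edges of $Y^-$. For large $R$, whp $|W_R\setminus W|\le\xi N/2$. Any added edge with all its ridges in $W$ is $R$-deep in $Y$.

We claim that there is a $\xi_1>0$, not depending on $R$, such that whp the following holds: whenever $|W\cap A|,|W\setminus A|\ge\xi N/2$, at least $\xi_1n^k$ of the $k$-sets with all ridges in $W$ cross $A$. Take a uniformly random sequence of $3d$ distinct vertices, and let $\sigma,\omega,\sigma'$ be its three blocks of length $d$. Consider the $2d$ sets of $k$ consecutive terms. The first contains $\sigma$, the last contains $\sigma'$, and successive ones share a ridge. Apart from $\sigma$ and $\sigma'$ they have $j\le2dk$ ridges, each containing a vertex of $\omega$. So two disjoint choices of $\omega$ give $2j$ distinct ridges.

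By local convergence and the second moment method, whp, for all but a proportion $o(1)$ of the choices of $\sigma$ and $\sigma'$, these $j$ ridges all lie in $W$ for at least a proportion $b(c_*-\eta)^j/2$ of the choices of $\omega$. When this happens with $\sigma\in W\cap A$ and $\sigma'\in W\setminus A$, one of the $2d$ sets crosses $A$. Each of them is a uniformly random $k$-set, and the claim follows.

In $\cT_{c_*-\eta}$ every component formed by deep edges is infinite. So, for any given $\kappa'$ and all large $R$, whp the $R$-deep edges of $Y^-$ divide $W$ into at most $\kappa'N$ components. Deleting $\kappa'N$ edges leaves at most $k\kappa'N$ components. Hence the number of subsets of $W$ crossed by fewer than $\kappa'N$ of these edges is $\exp(O(\kappa'\log(1/\kappa'))N)$.

For each such subset as in the claim, Chernoff's bound shows that at least $\xi_1\eta n^d/4$ added edges cross it and have all their ridges in $W$, except with probability $\exp(-\Omega(\xi_1\eta N))$. For small $\kappa'$, a union bound completes the proof.
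\end{proof}

\begin{lemma}\label{tight}
Let $Y=H_k(n,p)$ with $np\to c_*$. Then all but $\op(N)$ edges of $Y$ can be matched. Moreover, for every $\eps>0$ there is a $\kappa>0$ such that whp every set $C$ of deep edges with at most $|C|+\kappa N$ ridges satisfies
\[
 |C|\le\eps N\qquad\text{or}\qquad|C|\ge(b_*-\eps)N.
\]
\end{lemma}

\begin{proof}
Take $\kappa'$ from Lemma~\ref{exp} with $\xi=\eps/3$. We have $s_f\le\min_\sigma x_{\sigma f}$. If $s_f\le1/2$ and the $k$ values $x_{\sigma f}$ are within a factor $L$ of each other, then every $w_{f\sigma}\ge1/(2kL)$. So Lemma~\ref{tree} and local convergence give a $w_0>0$, depending only on $\kappa'$, with the following property. For any $\kappa>0$, if $h$ is small and then $R$ is large, whp $\sum_fs_f\le\kappa N$, and at most $\kappa'N/2$ of the $R$-deep edges have $\min_\sigma w_{f\sigma}<w_0$.

The $w_{f\sigma}$ form a fractional matching of total weight at least $|Y|-\kappa N$ in a bipartite graph, so there is a matching of at least this size. As $\kappa$ is arbitrary, the first statement follows.

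For the second, take $\kappa<\min\{\xi,w_0\kappa'/4\}$, and let $A\subseteq W_R$ be the set of ridges of $C$. By \eqref{frac}, at most $\kappa'N/2+2\kappa N/w_0<\kappa'N$ of the $R$-deep edges cross $A$. By Lemma~\ref{exp}, either $|A|<\xi N$ or $|A|>|W_R|-\xi N\ge(b_*-2\xi)N$. Finally, $\bigl||A|-|C|\bigr|\le\kappa N$, by \eqref{frac} and our assumption.
\end{proof}

\subsection{Large cycles cover almost all deep edges}\label{s3}

At $c=c_*$ there are at most about $c_*\rho_*N/k=b_*N$ deep edges. The next lemma is the heart of the proof.

\begin{lemma}\label{fill}
For every $\eps>0$ there is a constant $K$ with the following property. If $Y=H_k(n,p)$ with $np\to c_*$, then whp every $C\subseteq Y$ that contains no clique and has nullity at least $K$ satisfies $|C|\ge(b_*-\eps)N$.
\end{lemma}

\begin{proof}
We first fix the constants. By Cauchy--Schwarz and the bound on $\sum_\sigma\deg(\sigma)^k$, we may choose $0<\eps'<\eps$ so that whp any $\eps'N$ ridges lie in at most $\delta N/4$ edges in total. Take $\kappa$ from Lemma~\ref{tight} applied with $\eps'$, and put $L=\lceil1/\kappa\rceil+1$. Call an edge \emph{regular} if its ball of radius $4L+2$ in the incidence graph is a tree with at most $B$ nodes. Here $B$ is chosen so that whp at most $\delta N/4$ edges are not regular. Put $r=\lfloor\delta N/(2B)\rfloor$. Finally, let $\zeta>0$ be small in terms of all these constants, and let $K=\lceil c_*/\zeta\rceil$.

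Suppose that $Y$ has all the typical properties established so far, including $|Y|<c_*N$, and that $C$ violates the conclusion. Take $K$ independent cycles of $C$, and regard them as a map $z:C\to\FF_q^K$. Discarding edges, we may assume that $z$ never vanishes, so every edge of $C$ is deep.

Group the edges of $C$ into \emph{classes} according to the value of $z$ up to sign. Fewer than $K$ classes have more than $\zeta N$ edges, so some non-zero combination of our $K$ cycles vanishes on all such classes. By Lemma~\ref{small}, at least $\delta N$ edges therefore lie in classes of size at most $\zeta N$.

By Lemma~\ref{tight} we can match all but $o(N)$ edges of $C$. Give level $0$ to the ridges not used by this matching. Inductively, give level $j+1$ to each ridge, not yet assigned a level, that is matched to an edge containing a ridge of level $j$. Let $A_j$ be the set of ridges not assigned a level $j$ or less. For some $j\le1/\kappa$ we have $|A_j\setminus A_{j+1}|\le\kappa N$. The $|A_{j+1}|$ edges matched to $A_{j+1}$ have all their ridges in $A_j$. There are fewer than $(b_*-\eps)N$ of them, so Lemma~\ref{tight} gives $|A_{j+1}|\le\eps'N$. Thus all but $\eps'N$ ridges have level at most $L$.

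It follows that at least $\delta N/2$ edges of $C$ are regular, lie in classes of size at most $\zeta N$, and have all their ridges at level at most $L$. From these, greedily choose a set $E$ of $r$ edges at pairwise distance more than $4L+2$. Let $D$ be the set of their ridges.

Let $f\in E$, and let $\sigma\subset f$ be matched to an edge other than $f$. Following decreasing levels gives an alternating path of length at most $2L$ from $\sigma$ to an unused ridge. Since $f$ is regular, this path stays in the branch at $f$ containing $\sigma$. So the paths for different pairs $(f,\sigma)$ are disjoint. Deleting $E$ and switching along all these paths, we match all but $o(N)$ edges of $C\setminus E$, avoiding $D$. By Lemma~\ref{rk},
\[
 \dim Z(C\setminus E,D)\le N/K .
\]
The restriction $z_0$ of $z$ to $C\setminus E$ lies in $Z(C\setminus E,D)^K$. Its boundary $\partial z_0$ equals $\pm z(f)$ on every ridge of each $f\in E$, and vanishes elsewhere. We now show that this situation is unlikely.

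Call a map $y$ from ridges to $\FF_q^K$ a \emph{pattern} of a hypergraph $H$ if $y=\partial z_0$, where $z_0\in Z(C_0,D_0)^K$ for some $C_0\subseteq H$ and $D_0$ with $\dim Z(C_0,D_0)\le N/K$. If $|H|\le c_*N$, then $H$ has at most $2^{c_*N+N}q^N$ patterns.

Say that a $k$-set \emph{fits} $y$ if, up to sign, $y$ takes one value on all its ridges, and takes this value on at most $k\zeta N$ ridges altogether. By the Kruskal--Katona theorem, any $t$ ridges contain all the ridges of at most $t^{1+1/d}$ $k$-sets. So at most $N(k\zeta N)^{1/d}$ $k$-sets fit any given $y$.

We have found $r$ edges $E\subseteq Y$ that all fit one pattern of $Y\setminus E$. For fixed $E$ and $H$ disjoint from $E$, we have $\Pr(Y=H\cup E)\le(2p)^r\Pr(Y=H)$. So the expected number of such sets $E$, on the event $|Y|<c_*N$, is at most
\[
 (2^{c_*+1}q)^N\,\frac{\bigl(2pN(k\zeta N)^{1/d}\bigr)^r}{r!}
 \le(2^{c_*+1}q)^N\bigl(B''\zeta^{1/d}\bigr)^r,
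\]
where $B''$ does not depend on $\zeta$. As $r/N$ tends to a positive constant not depending on $\zeta$, this tends to $0$ when $\zeta$ is small enough.
\end{proof}

\subsection{The jump}

We return to the field $\FF$. It is convenient to allow repeated edges. Let $f_1,f_2,\ldots$ be independent uniformly random $k$-sets, and put $Y_m=\{f_1,\dots,f_m\}$, $\rho_m=\rho(Y_m)$ and $\cF_m=\sigma(f_1,\dots,f_m)$. Thus
\[
 \Pr\bigl(f_{m+1}\in\cl(Y_m)\mid\cF_m\bigr)=\rho_m .
\]
For $m=O(N)$, step $m+1$ increases the nullity by one with conditional probability $\rho_m-O(1/n)$, and otherwise leaves it unchanged.

If $m\sim cN/k$, then whp $Y_m$ lies between two hypergraphs $H_k(n,p)$ with $np\to c$, so the earlier results apply to it. Put $m_*=c_*N/k$. Until we say otherwise, $\tau$ and $T_x$ refer to the process $(Y_m)$.

\begin{lemma}\label{back}
Let $0<\eps<\ell/M$. The expected number of $m\le M$ such that at least $\ell$ edges of $Y_m$ lie in supports of cycles, but $\rho_m\le\ell/M-\eps$, is at most $1/\eps$.
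\end{lemma}

\begin{proof}
Let $E_m$ be the event in question, and let $m_0$ be the first time at which at least $\ell$ edges lie in supports of cycles. Given the multiset $\{f_1,\dots,f_m\}$, the last term $f_m$ is a uniformly random member. So on $E_m$ it lies in $\cl(Y_{m-1})$ with conditional probability at least $\ell/M$. Also, $E_m$ implies that either $E_{m-1}$ holds or $m_0=m$. Hence
\[
 \frac\ell M\Pr(E_m)\le\Pr\bigl(E_m,\ f_m\in\cl(Y_{m-1})\bigr)\le\Bigl(\frac\ell M-\eps\Bigr)\Pr(E_{m-1})+\Pr(m_0=m).
\]
Sum over $m\le M$.
\end{proof}

\begin{lemma}\label{jump}
(i) Let $M\sim cN/k$. If $c<c_*$, then $\rho_M=\op(1)$. If $c\ge c_*$, then $\beta(Y_M)=\psi(c)N+\op(N)$ and $\rho_M\le a(c)^k+\op(1)$, with equality if $c>c_*$.

(ii) We have $\tau=m_*+\op(N)$, and $T_x=\tau+\Op(1)$ for every fixed $0<x<\rho_*$.
\end{lemma}

\begin{proof}
(i) By the law of large numbers for martingales,
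\begin{equation}\label{sum}
 \beta(Y_M)=\sum_{m<M}\rho_m+\op(N).
\end{equation}
For $c=c_*$, Lemmas~\ref{rk} and~\ref{tight} give $\beta(Y_M)=\op(N)$. As $\rho_m$ is increasing, the statement for $c<c_*$ follows.

Now let $c\ge c_*$. Since every member of $\cl(Y_M)\setminus Y_M$ is deep, $\rho_M\le a(c)^k+\op(1)$. Together with \eqref{sum} and $d\psi/dc=a^k/k$, this gives $\beta(Y_M)\le\psi(c)N+\op(N)$. In the other direction, $\beta(Y_M)$ is at least the number of $R$-deep edges minus $|W_R|$. Letting $R\to\infty$ gives $\beta(Y_M)\ge\psi(c)N-\op(N)$. So the upper bound on $\rho_m$ is attained on average over $m_*\le m\le M$. As $\rho_m$ is increasing and $a$ is continuous, it is attained at $M$ when $c>c_*$.

(ii) Let $Q=\Op(1)$ be the number of cliques in $Y_{\lfloor2m_*\rfloor}$. By (i), $T_x=m_*+\op(N)$ for $0<x<\rho_*$. After time $T_x$, and up to time $2m_*$, each step increases the nullity with conditional probability at least $x-o(1)$. So, for each fixed $K$,
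\begin{equation}\label{K}
 \text{the nullity is at least $K+Q$ by time }T_x+\Op(1).
\end{equation}
Taking $K=1$ gives $\tau\le T_x+\Op(1)$.

A non-trivial cycle of $Y_\tau$ with minimal support has no clique in its support, as otherwise we could subtract a multiple of that clique's cycle. By Lemma~\ref{small}, whp it has at least $\delta N$ edges. Lemma~\ref{back}, with $M=\lfloor2m_*\rfloor$ and $\ell=\delta N$, now gives $T_{x_0}\le\tau+\Op(1)$ for some constant $0<x_0<\rho_*$. In particular $\tau=m_*+\op(N)$. We may therefore fix a deterministic $M\sim m_*$ with
\begin{equation}\label{M}
 (M-\tau)/\sqrt N\to\infty\quad\text{in probability.}
\end{equation}

Given $\eps>0$, take $K$ from Lemma~\ref{fill}. By \eqref{K} with $x=x_0$, at some time $\tau+\Op(1)$ we can delete one edge from each clique and still have nullity at least $K$. Apply Lemma~\ref{fill} to the remaining edges that lie in supports of cycles. This shows that whp there are at least $\ell=(b_*-\eps)N$ of them. Since $\ell/M\to\rho_*-k\eps/c_*$, Lemma~\ref{back} gives $T_x\le\tau+\Op(1)$ for every $x<\rho_*-k\eps/c_*$. As $\eps$ was arbitrary, we are done.
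\end{proof}

\subsection{The martingale}

Both theorems will follow from one central limit theorem. Below, $e$ is a uniformly random $k$-set, independent of everything else, and $\E_e$ denotes the average over $e$ alone.

\begin{lemma}\label{clt}
Let $c\ge c_*$ and $M\sim cN/k$, and suppose that $\rho_M=a(c)^k+\op(1)$. Let $X$ be a function of $f_1,\dots,f_{M+1}$. Suppose that, for each $i$, the difference $\E(X\mid\cF_i)-G_i(f_i)$ is $\cF_{i-1}$-measurable, where $G_i$ is an $\cF_{i-1}$-measurable function from $k$-sets to $[0,1]$. Suppose also that
\begin{equation}\label{G}
 \E\bigl|G_i(e)-\Pr(e\in\cl(Y_M)\mid\cF_{i-1},e)\bigr|\to0
\end{equation}
whenever $i\sim tN/k$ with $0<t<c$. Then $(X-\E X)/\sqrt N\dto\cN(0,U(c))$, and $U(c)>0$.
\end{lemma}

\begin{proof}
The Doob martingale of $X$ has increments $G_i(f_i)-\E_eG_i(e)$. These are bounded by $1$, and their conditional variances are
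\[
 v_i=\E_eG_i(e)^2-(\E_eG_i(e))^2 .
\]
By the martingale central limit theorem~\cite{Brown}, it suffices to show that $N^{-1}\sum_iv_i\to U(c)>0$ in probability.

Fix $t$ and let $i\sim tN/k$. Put $\widehat G(e)=\Pr(e\text{ is $R$-deep in }Y_M\mid\cF_{i-1},e)$. All but $O(N)$ members of $\cl(Y_M)$ are $R$-deep. So \eqref{G} and our assumption on $\rho_M$ give
\[
 \E|G_i(e)-\widehat G(e)|\le a_R^k-a^k+o(1).
\]
Let $Y_M'$ be a copy of $Y_M$ that is conditionally independent of it given $\cF_{i-1}$. Then $\E_e\widehat G(e)^2$ is the conditional expectation of the proportion of $k$-sets that are $R$-deep in both $Y_M$ and $Y_M'$.

The pair $(Y_M,Y_M')$ converges locally to the tree in which each ridge has $\Po(t)$ common child edges and $\Po(c-t)$ private ones of each kind. Let $\gamma_R$ be the probability that its root is $R$-frozen in both copies. Then $\E_e\widehat G(e)^2\to\gamma_R^k$ and $\E_e\widehat G(e)\to a_R^k$ in probability. The number of child edges that make the root $(R+1)$-frozen in at least one copy is Poisson with mean $2ca_R^d-t\gamma_R^d$, so
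\[
 1-2a_{R+1}+\gamma_{R+1}=\exp(-2ca_R^d+t\gamma_R^d).
\]
Thus $\gamma_R$ decreases to some $\gamma=\gamma(t)\in[a^2,a]$ satisfying
\begin{equation}\label{gam}
 t\gamma^d=\Lambda(\gamma),\qquad\text{where}\quad\Lambda(\gamma)=\log\frac{1-2a+\gamma}{(1-a)^2}.
\end{equation}
Letting $R\to\infty$, we conclude that $v_i\to\gamma(t)^k-a^{2k}$ in $L^1$.

The derivative of $\Lambda(\gamma)/\gamma^d$ has the sign of $\gamma/(1-2a+\gamma)-d\Lambda(\gamma)$. Since $\la>\la_0>1$ we have $a>1/2$, so this expression is decreasing in $\gamma$. At $\gamma=a$ it equals $e^\la-1-d\la>0$. Hence \eqref{gam} defines an increasing bijection from $t\in[0,c]$ to $\gamma\in[a^2,a]$. Integrating by parts,
\[
 \int_0^c\gamma(t)^k\,dt=ca^k-k\int_{a^2}^a\Lambda(\gamma)\,d\gamma=\la a-k(1-a)(\la-a)=kV(c).
\]
By dominated convergence,
\[
 \frac1N\sum_iv_i\to\frac1k\int_0^c\bigl(\gamma(t)^k-a^{2k}\bigr)\,dt=U(c)
\]
in $L^1$. The integrand is positive for $t>0$, so $U(c)>0$.
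\end{proof}

\begin{proof}[Proof of Theorem~\ref{th1}]
Take $M\sim m_*$ as in \eqref{M}. By Lemma~\ref{jump}, $\rho_M=\rho_*+\op(1)$. Let $\eta=\eta(n)\to0$ so slowly that $T_\eta$ and $T_{\rho_*-\eta}$ are both $\tau+\op(\sqrt N)$. Set
\[
 \varphi(x)=\min\{\max\{x,\eta\},\rho_*-\eta\},\qquad X=\sum_{m=0}^M\varphi(\rho_m).
\]
Then
\begin{equation}\label{Xtau}
 X=(\rho_*-\eta)(M+1)-(\rho_*-2\eta)\tau+\op(\sqrt N).
\end{equation}

Write $\rho_m^f=\rho(Y_m\cup\{f\})$. For $m\ge i$, the law of $Y_m$ given $\cF_{i-1}$ and $f_i=f$ is the law of $Y_{m-1}\cup\{f\}$ given $\cF_{i-1}$. So $\E(X\mid\cF_i)-G_i(f_i)$ is $\cF_{i-1}$-measurable, where
\[
 G_i(f)=\E\Bigl(\sum_{m=i-1}^{M-1}\bigl(\varphi(\rho_m^f)-\varphi(\rho_m)\bigr)\Bigm|\cF_{i-1}\Bigr).
\]
By the Steinitz exchange property, $f\in\cl(Y_{m+1})\setminus\cl(Y_m)$ if and only if $f_{m+1}\in\cl(Y_m\cup\{f\})\setminus\cl(Y_m)$. Given $\cF_m$, this has probability $\rho_m^f-\rho_m$. As $\varphi$ is increasing and $1$-Lipschitz, it follows that
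\begin{equation}\label{Gup}
 0\le G_i(f)\le\Pr(f\in\cl(Y_M)\mid\cF_{i-1}).
\end{equation}

On the other hand, $\rho_m^e$ has the same law as $\rho_{m+1}$, so the expectation of $G_i(e)$ telescopes. If $i\sim tN/k$ with $t<c_*$, then by Lemma~\ref{jump}(i),
\[
 \E G_i(e)=\E\varphi(\rho_M)-\E\varphi(\rho_{i-1})=\rho_*+o(1)=\E\rho_M+o(1).
\]
Together with \eqref{Gup}, this gives \eqref{G}. By Lemma~\ref{clt} and \eqref{Xtau}, there is a deterministic $m_n'$ such that $(\tau-m_n')/\sqrt N\dto\cN(0,U(c_*)/\rho_*^2)$. By Lemma~\ref{jump}(ii), $m_n'\sim m_*$.

It remains to remove the repeated edges, which turns $(Y_m)$ into $(H_m)$. For $m=O(N)$, each step is a repeat with conditional probability $O(1/n)$. So the number $m-|Y_m|$ of repeats has mean $O(N/n)$, and variance $O(N/n)$ by the Efron--Stein inequality. Over any given interval of $O(\sqrt N)$ steps it changes by $\op(\sqrt N)$. Hence removing the repeats shifts $\tau$ by a deterministic $o(N)$, up to an error $\op(\sqrt N)$. It does not increase any $|T_x-\tau|$, so the second statement follows from Lemma~\ref{jump}(ii).
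\end{proof}

\begin{proof}[Proof of Theorem~\ref{th2}]
From now on $\tau$ refers to $(H_m)$. Put $\mu=p\binom nk$, and write $H=H_\nu$, where $\nu$ has the binomial distribution with parameters $\binom nk$ and $p$, independently of the process. If $np\to c$, then $(\nu-\mu)/\sqrt N\dto\cN(0,c/k)$.

(i) By Theorem~\ref{th1} and \eqref{UV}, we have $\rho_*(\nu-\tau)/\sqrt N\dto X$. Before time $\tau$ the nullity is $\Op(1)$. Let $\omega\to\infty$ slowly. By Theorem~\ref{th1} and Lemma~\ref{jump}(i), $\rho(H_m)$ is $\op(1)$ up to time $\tau-\omega$, and is $\rho_*+\op(1)$ from time $\tau+\omega$ to time $\tau+\omega\sqrt N$. Each step increases the nullity with conditional probability $\rho(H_m)+O(1/n)$. Hence
\[
 \beta(H)=\rho_*(\nu-\tau)_++\op(\sqrt N),\qquad\rho(H)=\rho_*1_{\{\nu>\tau\}}+\op(1).
\]
Finally, $H$ has a non-trivial cycle only if $\nu\ge\tau$, and whp it has one when $\nu\ge\tau$: the nullity then exceeds the number of cliques, since $\Pr(X=0)=0$.

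(ii) By Lemma~\ref{jump}(i), and Theorem~\ref{th1} when $c=c_*$, we have $\rho(H_m)=a(c)^k+\op(1)$ uniformly over $m=\mu+O(\sqrt N)$. The first two statements follow from this and Lemma~\ref{jump}(i). Also,
\begin{equation}\label{last}
 \beta(H_\nu)=\beta(H_{\lfloor\mu\rfloor})+a(c)^k(\nu-\mu)+\op(\sqrt N).
\end{equation}

Choose $M$ with $\E|Y_{M+1}|=\mu+O(1)$. Then $|Y_{M+1}|=\mu+\op(\sqrt N)$, and $\rho_M=a(c)^k+\op(1)$. Let $X'$ be $M+1$ minus the rank of $\partial f_1,\dots,\partial f_{M+1}$. Up to a deterministic shift, $X'$ is $\beta(H_{\lfloor\mu\rfloor})+\op(\sqrt N)$. The term $f_i$ fails to raise the rank of the other $M$ terms exactly when it lies in their closure. So Lemma~\ref{clt} applies to $X'$, with $G_i(f)=\Pr(f\in\cl(Y_M)\mid\cF_{i-1})$.

The first two terms on the right of \eqref{last} are therefore independent and asymptotically normal, with variances $U(c)N$ and $ca^{2k}N/k$. These add up to $V(c)N$. By the Efron--Stein inequality $\beta(H)$ has variance $O(N)$, so we may centre it at its mean.
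\end{proof}

\end{document}
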